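\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\operatorname{N}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\HH}{\mathbb{H}^2}

\begin{document}

\title[Free quotients of Goeritz groups]{Free quotients of infinite rank for the Goeritz groups of stabilized Heegaard splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}


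\begin{abstract}
We prove that the Goeritz group of every twice-stabilized Heegaard splitting of genus at least $4$, of any closed orientable $3$-manifold, maps onto a free group of infinite rank. In particular, the genus-$g$ Goeritz group of the $3$-sphere is finitely generated if and only if $g \leq 3$. For $g \geq 4$, every countable group is a quotient of it, the Powell elements do not even generate it normally, and the reducing sphere complex and the primitive disk complex both have infinitely many components.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

A \textit{Heegaard splitting} $(V, W; \Sigma)$ of a closed orientable $3$-manifold $M$ expresses $M$ as the union of two handlebodies $V$ and $W$ with common boundary $\Sigma$.
Its symmetries form the \textit{Goeritz group} $\G(\Sigma)$, which we view as the subgroup of the mapping class group $\Mod(\Sigma)$ consisting of the classes that extend over both handlebodies.
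The $3$-sphere has only one splitting in each genus $g$ \cite{Wal68}, and we write $\G_g$ for its Goeritz group.

Goeritz \cite{Goe33} showed in 1933 that $\G_2$ is finitely generated.
Powell \cite{Pow80} proposed finite generating sets for all the groups $\G_g$ in 1980.
After Scharlemann \cite{Sch04} found a gap in the argument, the assertion that these sets generate became the \textit{Powell Conjecture}.
Behind the conjecture lies the more basic problem of whether $\G_g$ is finitely generated at all \cite[Problem 10.9]{CGK}, and Minsky asked the corresponding question for general splittings \cite{Gor07}.

Much of the work on these problems uses two complexes.
A \textit{reducing curve} is an essential simple closed curve in $\Sigma$ that bounds a disk in each handlebody.
We identify a reducing sphere with its curve, so that the \textit{reducing sphere complex} $\mathcal{R}(\Sigma)$ is the subcomplex of the curve complex spanned by the reducing curves.
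The \textit{primitive disk complex} $\mathcal{P}(V)$ is spanned by the boundaries of those disks in $V$ that meet some disk in $W$ transversely in one point.
Akbas \cite{Akb08} and Cho \cite{Cho08} obtained a finite presentation of $\G_2$ from complexes of these two kinds.
Zupan \cite{Zup20} showed that the Powell Conjecture is equivalent to the connectivity of the reducing sphere complexes.
The genus-$3$ case was settled by Freedman and Scharlemann \cite{FS18}, and again by Cho, Koda and Lee \cite{CKL24}, who proved that $\mathcal{R}(\Sigma)$ is connected in that genus.
As a route to higher genera, they asked whether any two primitive disks in $V$ are connected by a primitive weak reducing sequence \cite[Question 4.2]{CKL24}; see also \cite{CKL26, CL22}.

For arbitrary $g$, Scharlemann proved that $\G_g$ is generated by the conjugates of the Powell elements together with all \textit{eyeglass twists} \cite{Sch20}, and that the Powell Conjecture holds stably \cite{Sch22}.
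A proof of the conjecture in all genera has been announced by Iguchi \cite{Igu26}.
Our results are consistent with Scharlemann's, but they contradict the main claim of \cite{Igu26} for every $g \geq 4$.
We have not located the source of the disagreement in that preprint, and our proof makes no use of it.

\bigskip

In this paper, we show that finite generation fails in a strong form, and that it fails in every closed orientable $3$-manifold.
We compress $\Sigma$ along a suitable disk in $W$ and follow one of the two scars in the universal cover of the compressed surface.
Each disk in $V$ confines the scar to a convex region of this plane.
We construct lines, called walls, that are missed by all the regions coming from reducing curves.
Recording the walls crossed between a reducing curve and its image gives a homomorphism to a free group, and suitable eyeglass twists have independent images.

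Several of the tools are adapted from earlier work.
Eyeglass twists were introduced in \cite{FS18}.
The convex regions are those of Kent, Leininger and Schleimer \cite{KLS09}.
Our projection of disks is modeled on the subsurface projections of disk sets studied by Li \cite{Li12} and by Masur and Schleimer \cite{MS13}, and Lemma \ref{lem:two_heights} is an analogue of Behrstock's inequality \cite{Beh06}.

Call a splitting a \textit{double} if the same curves bound disks in its two handlebodies.
Thus the double of genus $n$ is the standard splitting of $\#^n (S^1 \times S^2)$.
Let $F_\infty$ be the free group of countably infinite rank.
Our main result is the following.

\begin{theorem}\label{main_theorem}
Let $(V, W; \Sigma)$ be a connected sum of two Heegaard splittings, each of genus at least $2$, neither of which is a double.
Then there is a surjective homomorphism $\G(\Sigma) \to F_\infty$.
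Its kernel contains every element that preserves a component of $\mathcal{R}(\Sigma)$ or of $\mathcal{P}(V)$.
\end{theorem}

\begin{corollary}\label{cor:stabilized}
Let $(V, W; \Sigma)$ be a twice-stabilized Heegaard splitting of genus at least $4$ of any closed orientable $3$-manifold.
Then $\G(\Sigma)$ maps onto $F_\infty$.
In particular, it is not finitely generated and $H_1(\G(\Sigma); \mathbb{Q})$ is infinite-dimensional.
Both $\mathcal{R}(\Sigma)$ and $\mathcal{P}(V)$ have infinitely many components.
\end{corollary}

Neither number in this statement can be lowered.
The group $\G_3$ is finitely generated, and so is the Goeritz group of a splitting of high distance that has been stabilized once \cite{Joh11}.

\begin{corollary}\label{cor:sphere}
The group $\G_g$ is finitely generated if and only if $g \leq 3$.
For $g \geq 4$, the quotient of $\G_g$ by the normal closure of the Powell elements maps onto $F_\infty$, and there are two primitive disks in $V$ that are not connected by any primitive weak reducing sequence.
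\end{corollary}

\section{Cycles and projections of meridians}\label{sec:projections}

By a \emph{curve} we mean an essential simple closed curve, usually taken up to isotopy.
Equal curves count as disjoint.
We write $\N(\cdot)$ for a regular neighborhood, $\tau_c$ for the Dehn twist about $c$, and $\dist$ for the distance in the curve graph.
A \emph{meridian} of a $3$-manifold $H$ is a curve in $\partial H$ that bounds a disk in $H$, and $\M(H)$ is the set of meridians.
A \emph{band sum} of a non-separating curve $c$ is the boundary of a one-holed torus containing $c$.
Band sums of meridians are meridians.

\vspace{1em}

Let $\beta$ be a non-separating curve in a closed orientable surface $\Sigma$ of genus at least $2$.
Let $Y$ be the closure of $\Sigma - \N(\beta)$, and let $S$ be the closed surface obtained from $Y$ by attaching two disks, called the \emph{caps}.
If a curve $x \neq \beta$ is in minimal position with $\beta$, we call the components of $x \cap Y$ the \emph{pieces} of $x$.
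A piece that is an arc is \emph{returning} if its ends lie on the same component of $\partial Y$, and \emph{passing} otherwise.

\begin{lemma}\label{lem:returning}
A returning piece, closed up by an arc in a cap, is essential in $S$.
\end{lemma}

\begin{proof}
Let $\beta^+$ be the component of $\partial Y$ containing the ends of the piece, and let $\beta^-$ be the other one.
If the conclusion fails, then the piece cuts off an annulus from $Y$ having $\beta^-$ as a boundary component.
By minimal position, every piece starting on $\beta^-$ ends on $\beta^+$.
Then $x$ meets $\beta^+$ more often than $\beta^-$, which is absurd.
\end{proof}

A \emph{cycle} of $x$ with respect to $\beta$ is one of the following:
\begin{itemize}
\item the curve $x$ itself, if it lies in $Y$ and is essential in $S$;
\item a returning piece of $x$; or
\item the union of two passing pieces of $x$ that are not parallel in $Y$.
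\end{itemize}
Each cycle $a$ closes up through the caps to a curve $\bar a$ in $S$.

From now on, $(V, W; \Sigma)$ is a Heegaard splitting of genus at least $4$, and $\beta$ is a non-separating meridian of $W$.
Then $S$ bounds the handlebody $W_\beta$ obtained by cutting $W$ along a disk bounded by $\beta$.
Since $S$ has genus at least $3$, two curves meeting in at most four points cannot fill $S$, and so they are at distance at most $2$.
In particular, if $a$ and $a'$ are cycles of disjoint curves, then $\dist(\bar a, \bar a') \leq 2$, because $\bar a$ and $\bar a'$ need meet only once in each cap.
If $x$ has a cycle, we define its \emph{height} by
\[ \hgt_\beta(x) = \min \{ \dist(\bar a, \M(W_\beta)) \mid a \text{ is a cycle of } x \}. \]

\begin{lemma}\label{lem:wave}
Let $x$ be a meridian of $W$ that is neither $\beta$ nor a band sum of $\beta$.
Then $x$ has a cycle $w$, consisting of one piece, with $\bar w \in \M(W_\beta)$.
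\end{lemma}

\begin{proof}
If $x$ lies in $Y$, take $w = x$.
Otherwise choose disks in $W$ bounded by $x$ and $\beta$ that meet only in arcs.
An outermost subdisk of the first disk gives a returning piece $w$ such that $\bar w$ bounds a disk in $W_\beta$.
\end{proof}

\begin{lemma}\label{lem:two_heights}
Let $\beta$ and $\beta'$ be distinct non-separating meridians of $W$, and let $x$ be a curve that has a cycle with respect to each of them.
Then $\hgt_\beta(x) \leq 4$ or $\hgt_{\beta'}(x) \leq 4$.
\end{lemma}

\begin{proof}
Put the three curves in pairwise minimal position without triple points.
If some cycle of $x$ with respect to $\beta'$ is disjoint from $\beta$, then Lemma \ref{lem:wave}, applied to $\beta$ with respect to $\beta'$, gives $\hgt_{\beta'}(x) \leq 2$.
So suppose that there is no such cycle.
In particular $x$ meets $\beta$.

Let $a$ be a cycle of $x$ with respect to $\beta$; it consists of one or two arcs.
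Consider the subarcs of $a$ between consecutive crossings with $\beta'$.
They give pieces of $x$ with respect to $\beta'$ that miss $\beta$, so they are all passing and mutually parallel.
Hence their union with $\beta'$ lies in a one-holed torus, and each arc of $a$ crosses $\beta'$ always in the same direction.

Let $w \subset \beta'$ be the cycle with respect to $\beta$ given by Lemma \ref{lem:wave}.
Let $R$ be a regular neighborhood in $S$ of the union of $w$ and the subarcs above.
Then $R$ has genus at most $1$, and $\partial R$ meets $\bar a$ at most four times and $\bar w$ at most twice.
If some component of $\partial R$ is essential in $S$, we obtain $\dist(\bar a, \bar w) \leq 4$.
Otherwise each component of $R$ lies in a disk.
Two consecutive crossings of an arc of $a$ with $w$ would give a loop in $R$ having algebraic intersection number $\pm 1$ with $\bar w$.
Thus each arc of $a$ meets $w$ at most once, and $\dist(\bar a, \bar w) \leq 2$.
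\end{proof}

For the rest of the proof of Theorem \ref{main_theorem}, assume that
\[ (V, W; \Sigma) = (V_0, W_0; \Sigma_0) \,\#\, (V_1, W_1; \Sigma_1) \]
as in its statement.
A handlebody is determined by a cut system.
Hence each of the two handlebodies of either summand has a non-separating meridian that is not a meridian of the other.
By Theorem \ref{thm:pA}, some pseudo-Anosov map of $\Sigma_0$ extends over $W_0$ and has attracting lamination outside the closure of $\M(V_0)$.
Apply a high power of it to a non-separating meridian of $W_0$.
By Lemma \ref{lem:neighborhood}, we obtain a non-separating meridian $\beta$ of $W_0$ such that
\begin{equation}\label{eq:beta}
\dist(\beta, \M(V_0)) \geq 3 \quad \text{in } \Sigma_0.
\end{equation}
We fix this curve $\beta$, and form the connected sum away from it.

Let $Y_0$ be the closure of $\Sigma_0 - \N(\beta)$, and let $S_0$ be $Y_0$ with the two caps attached.
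The genus of $S_0$ is positive.
Using a collar $\Sigma_0 \times [0,1]$ in $V_0$ with $\Sigma_0 \times \{1\} = \partial V_0$, set
\[ C^\circ = (Y_0 \times [0,1]) \,\natural\, V_1 \subset V, \qquad C = (S_0 \times [0,1]) \,\natural\, V_1 \supset C^\circ . \]
Then $C$ is an aspherical compression body with boundary components $S$ and $S_0 \times \{0\}$.
Let $b$ be the center of one of the caps, and let $\alpha = \{b\} \times [0,1] \subset C$.
The frontier $F$ of $C^\circ$ in $V$ is a copy of $Y_0$ with $\partial F = \partial Y$.
The closure $V_0'$ of $V - C^\circ$ is a copy of $V_0$ with boundary $F \cup \N(\beta)$.
The surface $F$ is incompressible in $C^\circ$, and also in $V_0'$ by \eqref{eq:beta}.

Let $\D$ be the set of meridians of $V$ lying in $Y$.
We make it a graph by joining disjoint curves.

\begin{lemma}\label{lem:D}
Every $y \in \D$ bounds a disk in $C^\circ - F$, and hence in $C - \alpha$.
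Moreover, $y$ is essential in $S$.
\end{lemma}

\begin{proof}
The first assertion follows from the incompressibility of $F$.
If $y$ bounded a disk in $S$, that disk would contain a cap.
The two disks would then give a sphere in $C$ meeting the vertical arc below the center of this cap exactly once.
This is impossible since $C$ is aspherical.
\end{proof}

In particular, each $y \in \D$ determines a curve $\bar y$ in $S$.
For a meridian $x$ of $V$, define
\[ \pi(x) = \{ y \in \D \mid y \text{ is disjoint from some cycle of } x \}. \]
This definition is equivariant under the mapping classes of $V$ that preserve $\beta$.

\begin{lemma}\label{lem:projection}
For every meridian $x$ of $V$, the set $\pi(x)$ is non-empty and connected.
If $x$ and $x'$ are disjoint meridians of $V$, then $\pi(x) \cap \pi(x') \neq \emptyset$.
\end{lemma}

\begin{proof}
We first find a cycle $a$ of $x$ and disjoint disks in $C^\circ$, one for each piece of $a$, such that the boundary of each disk consists of that piece and possibly an arc in $F$.
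If $x \subset Y$, this is Lemma \ref{lem:D}.

Otherwise take a disk bounded by $x$ that meets $F$ only in arcs.
The arcs cut it into regions lying alternately in $C^\circ$ and $V_0'$.
An outermost region cannot lie in $V_0'$, for its boundary would be a meridian of $V_0'$ crossing $\beta$ once, contrary to \eqref{eq:beta}.
So each outermost region lies in $C^\circ$ and contains one piece of $x$.
If one of these pieces is returning, we are done.
Suppose that they are all passing.
Looking at the tree dual to the arcs, we find a region $Q \subset V_0'$ all of whose neighbors, with at most one exception, are outermost.
Then $\partial Q$ crosses $\beta$ always in the same direction, so it is a meridian of $V_0'$ in minimal position with $\beta$.
By \eqref{eq:beta}, its arcs cut $F$ into disks, and hence fall into at least $1 - \chi(F) \geq 3$ parallel classes.
Thus two outermost regions meet $F$ in non-parallel arcs.
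Their pieces close up to a loop that is homotopic in $C$ to an essential loop of $S_0 \times \{0\}$, and so they form a cycle.

Let $\Delta$ be the union of the disks just found, and let $y \in \D$ bound a disk $D_y \subset C^\circ - F$.
We may assume that $D_y \cap \Delta$ consists of arcs, and these have their ends on $a$.
Surgery on $D_y$ along an outermost subdisk of $\Delta$ missing $F$ produces two disks that are disjoint from $D_y$ and meet $a$ less often.
At least one of them has essential boundary.
Repeating this, we join $y$ by a path in $\D$ to a curve disjoint from $a$.
The curves of the path lie in a small neighborhood of the union of $y$ and the pieces of $a$ that meet $y$.
Hence, if $y$ misses a given cycle of $x$ or of $x'$, so does the whole path.
The same surgery, performed on two disks bounded by curves of $\D$, shows that the curves of $\D$ disjoint from $a$ form a connected set.
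All the assertions follow.
\end{proof}

Let $x$ and $x'$ be disjoint meridians of $V$, let $a'$ be a cycle of $x'$, and let $y \in \pi(x)$ and $y' \in \pi(x')$.
From the definitions we have
\begin{equation}\label{eq:lipschitz}
\dist(\bar y, \bar a') \leq 3 \quad \text{and} \quad \dist(\bar y, \bar y') \leq 4.
\end{equation}
By Lemma \ref{lem:D}, a reducing curve is neither $\beta$ nor a band sum of $\beta$.
So every reducing curve has height $0$, by Lemma \ref{lem:wave}.

\section{Walls and eyeglass twists}\label{sec:walls}

A mapping class $f$ of $\Sigma$ that preserves $\beta$ induces a class $\bar f \in \Mod(S)$.
If $f$ also preserves the two sides of $\beta$, it induces a class $\rho(f) \in \Mod(S, b)$.
Let $\T < \Mod(\Sigma)$ be generated by the twists about the curves of $\D$.
Its elements extend over $V$, and they preserve $\D$ and the sides of $\beta$.
In general they do not extend over $W$.

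Some non-separating meridian of $V_1$ is not a meridian of $W_1$, and hence is not a meridian of $W_\beta$.
Every band sum in $S$ of a non-separating meridian of $V_1$ is represented by a curve of $\D$.
So Theorem \ref{thm:pA} provides $\psi \in \T$ such that $\bar\psi$ is pseudo-Anosov and its attracting lamination $\lambda^+ \in \PML(S)$ is not in the closure of $\M(W_\beta)$.
Let $\lambda^-$ be the repelling lamination.

Fix a non-separating meridian $d \in \D$ of $V_1$, bounding a disk $D \subset C - \alpha$.
Fix also a curve $q \subset S - d$ that is non-trivial in $\pi_1(C)$, and a hyperbolic metric on $S$ in which $d$ and $q$ are geodesics.
Let $p : \HH \to S$ be the universal covering, and choose $\tilde b \in p^{-1}(b)$.
The group $\Mod(S,b)$ acts on $\pi_1(S,b)$, and hence on $\partial \HH$.
By the Birman exact sequence \cite{FM12}, the kernel of $\Mod(S,b) \to \Mod(S)$ is $\pi_1(S,b)$, acting by deck transformations.

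For $y \in \D$, let $y^*$ be the geodesic isotopic to $y$ in $S$.
The component of $\HH - p^{-1}(y)$ containing $\tilde b$ corresponds to a component $U_y$ of $\HH - p^{-1}(y^*)$.
This is an open convex set, and we denote its limit set by $\Lambda(y) \subset \partial\HH$.
Both depend only on the isotopy class of $y$ in $S - b$.
We write $\D_b$ for the set of these isotopy classes.
The set $\Lambda(y)$ is the limit set of the fundamental group of the component of $S - y$ containing $b$, so it is equivariant under $\Mod(S,b)$.
If $y$ and $y'$ are disjoint, then $\Lambda(y) \cap \Lambda(y') \neq \emptyset$, since the component of $S - (y \cup y')$ containing $b$ carries a non-trivial loop.

Let $\widetilde C$ be the universal cover of $C$.
The preimage $\widetilde S$ of $S$ is connected, and $p$ factors through a covering $\kappa : \HH \to \widetilde S$.
The lift of $\alpha$ at $\kappa(\tilde b)$ ends on a component $P$ of the preimage of $S_0 \times \{0\}$.
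For $z \in \HH$, choose an isotopy of $C$, supported in a collar of $S$, whose lift to $\HH$ carries $\tilde b$ to $z$.
Let $\phi_z$ be its final map, and put $\alpha_z = \phi_z(\alpha)$.
Then $\alpha_z$ lifts to an arc joining $\kappa(z)$ to $P$.
The map $\phi_z|_S$ is determined by $z$ up to isotopy relative to $b$.

\begin{lemma}\label{lem:moving}
Let $y \in \D$.
If $z \in U_y$, then $y^*$ bounds a disk in $C$ disjoint from $\alpha_z$.
If $z$ lies in a component of $\HH - p^{-1}(y^*)$ adjacent to $U_y$, then $y^*$ bounds a disk meeting $\alpha_z$ once.
\end{lemma}

\begin{proof}
An isotopy of $S$ taking $y$ to $y^*$ carries $\tilde b$ into $U_y$.
In the first case we can move this point on to $z$ while keeping $y^*$ fixed.
Hence $\phi_z^{-1}(y^*)$ is isotopic to $y$ in $S - b$, and it bounds a disk disjoint from $\alpha$.
In the second case $\phi_z^{-1}(y^*)$ is obtained from $y$ by an isotopy crossing $b$ once.
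Dragging the disk along creates one intersection with $\alpha$.
Now apply $\phi_z$.
\end{proof}

We also need the following \emph{parity principle}.
Suppose that the boundaries of two properly embedded disks in $\widetilde C$ are homotopic in $\widetilde S - \kappa(z)$.
Then one disk separates $\kappa(z)$ from $P$ if and only if the other does.
Indeed, the two disks and the homotopy form a $2$-cycle in the contractible space $\widetilde C$, and this cycle has even intersection number with an arc from $\kappa(z)$ to $P$.

The next lemma constructs a wall.

\begin{lemma}\label{lem:wall}
There are an open neighborhood $\OO$ of $\lambda^-$ in $\PML(S)$, not containing $\bar d$, and a path $L : \mathbb{R} \to \HH$ with the following properties.
\begin{enumerate}
\item The path $L$ crosses $p^{-1}(d)$ exactly twice, passing from a region $U_1$ into $U_d$ and then into a region $U_2$. The two crossings of $p \circ L$ with $d$ have the same sign.
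\item The two ends of $L$ run along lifts $A_1 \subset U_1$ and $A_2 \subset U_2$ of $q$.
\item If $y \in \D$ and $\bar y \in \OO$, then $L$ misses $U_y$ and the ideal endpoints of $L$ are not in $\Lambda(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\noindent Step $1$. The neighborhood $\OO$.

There are $\OO$ and $r > 0$ such that every segment of length $r$ in a simple closed geodesic belonging to $\OO$ crosses $d$.
Otherwise, a Hausdorff limit of geodesics converging to $\lambda^-$ would contain a minimal sublamination that crosses neither $d$ nor $\lambda^-$.
This is impossible because $\lambda^-$ is minimal and filling.
Shrinking $\OO$, we may also assume that all curves in $\OO$ cross $q$.

\vspace{0.5em}

\noindent Step $2$. A half-space far from $P$.

Let $S_d$ be the surface obtained by compressing $S$ along $D$, and let $r'$ be $r$ plus the length of $d$.
List as $u_1, \ldots, u_k$ the simple closed geodesics in $S - d$ of length at most $r'$ that are meridians of $C$ and are essential in $S_d$.
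Increasing $r$, we may assume that $k \geq 1$.
Each $u_j$ bounds a disk $D_j \subset C - D$.
Choose $s > 0$ such that any loop of length at most $r'$ homotopic to some $u_j$ is homotopic to it by a homotopy with tracks of length at most $s$.

Cut $\widetilde C$ along the lifts of $D$, and let $X$ be the component containing $P$.
It is the universal cover of $C$ cut along $D$, so its stabilizer acts on it cocompactly.
The surface $X \cap \widetilde S$ is connected, and its interior is $\kappa(U_d)$.
A lift of $D_j$ lying in $X$ divides $\widetilde C$ into two closed parts.
We call the part not containing $P$ a \emph{$j$-half-space}.
Its intersection with $X$ is non-compact, since otherwise $u_j$ would be null-homotopic in $S_d$.

Given a half-space $H$, a compact set $Q$ and an index $j$, there is a $j$-half-space in $H - Q$.
To see this, enlarge $Q$ to a connected compact set containing the frontier of $H$.
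By cocompactness, some lift of $D_j$ lies in $(H \cap X) - Q$, and we take the side of it that misses $Q$.

Now choose $H_1 \supset H_2 \supset \cdots \supset H_k$, where $H_j$ is a $j$-half-space with frontier $\widetilde D_j$.
Then choose a half-space $H \subset H_k$ missing the closed $s$-neighborhoods in $\widetilde S$ of all the circles $\partial \widetilde D_j$.
The parity principle gives:
\begin{itemize}
\item[$(*)$] If $\kappa(z) \in H$, and a disk in $C$ has boundary of length at most $r'$ homotopic in $S$ to some $u_j$, then a lift of this disk separates $\kappa(z)$ from $P$.
\end{itemize}

\vspace{0.5em}

\noindent Step $3$. The path $L$.

The surface $H \cap X \cap \widetilde S$ is connected.
By cocompactness, it has boundary circles lying over each of the two sides of $d$.
Join a circle of one kind to a circle of the other by a path through its interior, and lift the path to the closure of $U_d$.
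Let $U_1$ and $U_2$ be the regions adjacent to $U_d$ at the two endpoints.
Extend the lifted path into each $U_i$ until it reaches a lift $A_i$ of $q$, and then along $A_i$ to infinity.
This defines $L$, satisfying (1) and (2).
Each $\kappa(U_i)$ lies beyond a lift of $D$ contained in $H$, so $\kappa \circ L$ stays in the interior of $H$.

\vspace{0.5em}

\noindent Step $4$. Proof of (3).

Since $y^*$ crosses $q$, lifts of $y^*$ cut off arbitrarily small neighborhoods of each endpoint of $A_i$.
So these endpoints are not in $\Lambda(y)$.

Suppose that $L$ meets $U_y$.
Since $U_y$ is open, it contains a point $z \in U_1 \cup U_d \cup U_2$ with $\kappa(z) \in H$.
By Lemma \ref{lem:moving}, the curve $y^*$ bounds a disk $D_y$ missing $\alpha_z$, and $d$ bounds a disk $D'$ meeting $\alpha_z$ at most once.
Surgery on $D'$ along innermost disks of $D_y$ removes all circles of $D_y \cap D'$ without adding intersections with $\alpha_z$.
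As $y^*$ crosses $d$, some arcs remain.
Let $\Delta$ be an outermost subdisk of $D_y$.
The arc $\Delta \cap D'$ cuts $D'$ into two disks, one of which misses $\alpha_z$.
The union of this one with $\Delta$ is a disk $D''$ disjoint from $\alpha_z$.

The boundary of $D''$ consists of an arc of $d$ and a returning piece of $y^*$ with respect to $d$.
Its length is at most $r'$, and it is essential in $S_d$ by Lemma \ref{lem:returning}.
Hence it is homotopic to some $u_j$.
By $(*)$, a lift of $D''$ separates $\kappa(z)$ from $P$.
But a lift of $\alpha_z$ joins $\kappa(z)$ to $P$ and misses all lifts of $D''$, a contradiction.
\end{proof}

Let $\ell$ be the geodesic between $U_d$ and $U_2$.
There is an embedded arc $\gamma$ from $b$ to $d$, otherwise disjoint from $d$, whose lift at $\tilde b$ ends on $\ell$.
It is obtained from any arc reaching the correct side of $d$ by pushing $b$ along a suitable loop in $S - d$.
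We may assume that $\gamma$ meets the caps in a single radius, and regard it as an arc in $\Sigma$ from $\beta$ to $d$.
Let $c$ be the third boundary curve of the pair of pants determined by $\beta \cup \gamma \cup d$.
The associated \emph{eyeglass twist} is
\[ T = \tau_c \, \tau_d^{-1} \tau_\beta^{-1}. \]
The class $\tau_c \tau_d^{-1}$ slides a foot of a handle of $W$ around $d$, so $T$ extends over $W$.
Symmetrically, it extends over $V$.
The same reasoning applies to $\beta \cup f(\gamma) \cup f(d)$, so
\[ f T f^{-1} \in \G(\Sigma) \quad \text{for every } f \in \T. \]
The element $t = \rho(T)$ lies in $\pi_1(S,b)$ and generates the stabilizer of $\ell$.
If we mark the center of the other cap instead of $b$, then $T$ induces the trivial mapping class.

Let $I$ be one of the two open intervals of $\partial\HH$ bounded by the endpoints of $L$.
For $y \in \D_b$, set $\sigma(y) = 1$ if $\Lambda(y) \subset I$, and $\sigma(y) = 0$ otherwise.

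\begin{lemma}\label{key_lemma}
Let $y, y' \in \D_b$ satisfy $\bar y, \bar y' \in \OO$, and let $E$ be a subgroup of $\pi_1(S,b)$ that preserves $\D_b$.
\begin{enumerate}
\item If $y$ and $y'$ are disjoint, then $\sigma(y) = \sigma(y')$.
\item We have $\sigma(ey) = \sigma(ey')$ for all but finitely many $e \in E$.
\item If $t \in E$, then $\sum_{e \in E} \big( \sigma(ety) - \sigma(ey) \big) \neq 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:wall} and the convexity of $U_y$, the set $\Lambda(y)$ lies in one component of $\partial\HH - \partial I$.
The same holds for $y'$, and (1) follows since $\Lambda(y)$ meets $\Lambda(y')$.

We claim that no non-trivial $e \in E$ preserves $A_1$ or $A_2$.
For any $e \in E$, the curve $ed$ belongs to $\D_b$, has geodesic representative $d$, and satisfies $U_{ed} = eU_d$.
By Lemma \ref{lem:moving} and the parity principle, no lift of $D$ separates $\kappa(eU_d)$ from $P$.
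Hence the image of $e$ in $\pi_1(C)$ preserves $X$.
If $e$ preserves $A_i$, this image also preserves the adjacent component containing $\kappa(U_i)$.
It then preserves the disk between the two components, and so it is trivial.
Since $q$ has infinite order in $\pi_1(C)$, we get $e = 1$.

A compact subset of $\HH$ meets only finitely many lifts of $q$.
By the claim, it therefore meets $eL$ for only finitely many $e \in E$.
In other words, $L$ projects to a proper path in $\HH / E$.

Choose a compact path $\zeta$ from $U_y$ to $U_{y'}$.
By Lemma \ref{lem:wall}, applied to $ey$ and $ey'$, the path $e^{-1}L$ misses both regions.
Extending $\zeta$ to infinity inside them, we see that its algebraic intersection number with $e^{-1}L$ is $\sigma(ey') - \sigma(ey)$, for a suitable orientation of $L$.
This proves (2).

For (3), take $y' = ty$, and let $\zeta$ run from a point $z$ to $tz$.
The sum is then the intersection number in $\HH/E$ of the proper path $L$ with the loop given by $\zeta$.
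This loop is freely homotopic to the closed geodesic given by $\ell / \langle t \rangle$, which lies over $d$.
By Lemma \ref{lem:wall} (1), the path $L$ crosses that geodesic at least once, and all the crossings have the same sign.
\end{proof}

We now use $\T$ to make infinitely many independent copies of the wall.
Let $\Mod(W_\beta) < \Mod(S)$ be the group of classes that extend over $W_\beta$.
By a theorem of Masur \cite{Mas86}, it acts properly discontinuously on the open subset of $\PML(S)$ consisting of the laminations that have non-zero intersection number with every point in the closure of $\M(W_\beta)$.

\begin{lemma}\label{lem:zones}
There are open sets $\U_i \subset \PML(S)$ and elements $f_i \in \T$, for $i = 1, 2, \ldots$, with the following properties.
\begin{enumerate}
\item Every curve in $\U_i$ is at distance at least $8$ from $\M(W_\beta)$.
\item If $h \in \Mod(W_\beta)$, and a curve in $\U_i$ is within distance $4$ of a curve in $h\U_j$, then $i = j$ and $h = 1$.
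\item We have $\bar f_i(\PML(S) - \OO) \subset \U_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lamination $\lambda^+$ is filling and uniquely ergodic, so it lies in Masur's open set.
Hence its stabilizer $\Phi$ in $\Mod(W_\beta)$ is finite, and $\lambda^+$ has an open neighborhood $\U$ with $h\U \cap \U = \emptyset$ for $h \notin \Phi$.
By Lemma \ref{lem:neighborhood}, we may assume that $\U$ satisfies (1).

Take three non-separating meridians $m_1, m_2, m_3$ of $V_1$ that bound a pair of pants in $Y$ with connected complement.
For large $n$, the weighted multicurve $\nu = \bar\psi^n(m_1 + 2m_2 + 3m_3)$ lies in $\U$.
An element of $\Phi$ fixing $\nu$ preserves each of its three curves.
Realized as an isometry of a hyperbolic metric, it preserves the pair of pants that they bound, because $S$ has genus at least $3$.
It then fixes the seams of the pants pointwise, so it is the identity.
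Thus $\nu$ has an open neighborhood $\U' \subset \U$ whose translates under $\Mod(W_\beta)$ are pairwise disjoint.

By Lemma \ref{lem:twisting}, there are distinct points $\lambda_i \in \U'$ in the $\T$-orbit of $\lambda^+$ that converge to $\nu$.
Give them pairwise disjoint open neighborhoods $\U_i' \subset \U'$.
Apply Lemma \ref{lem:neighborhood} to the set of curves outside $\U_i'$.
It gives an open neighborhood $\U_i \subset \U_i'$ of $\lambda_i$ such that every curve within distance $4$ of a curve in $\U_i$ lies in $\U_i'$.
Now (1) and (2) hold.
For (3), let $f_i$ be a high power of $\psi$ followed by an element of $\T$ taking $\lambda^+$ to $\lambda_i$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof_of_main_theorem}

Write $\G = \G(\Sigma)$.
In this section, a meridian always means a meridian of $V$.
Let $J < \G$ consist of the elements $h$ that preserve $\beta$ and satisfy $\bar h = 1$.
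Let $J^+ < J$ be the subgroup, of index at most $2$, that preserves the sides of $\beta$.
Let $K$ be the kernel of $\rho : J^+ \to \pi_1(S,b)$.
For a meridian $x$, define
\[ \varepsilon_i(x) = \begin{cases} 1 & \text{if } \sigma(f_i^{-1} y) = 1 \text{ for all } y \in \pi(x), \\ 0 & \text{otherwise.} \end{cases} \]
Since $K$ acts trivially on $\D_b$, the number $\varepsilon_i(h^{-1}x)$ depends only on $x$, $i$ and the coset $hK \in \G/K$.

A \emph{block} is a pair $B = (i, fJ)$ with $f \in \G$, and $i$ is its \emph{color}.
We say that $x$ is \emph{active} in $B$ if $\bar y \in \U_i$ for some $y \in \pi(f^{-1}x)$.
The group $\G$ permutes the blocks, preserving their colors and the relation of being active.

\begin{lemma}\label{lem:active}
If disjoint meridians $x$ and $x'$ are active in blocks $B$ and $B'$, respectively, then $B = B'$.
In particular, each meridian is active in at most one block.
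A meridian disjoint from a reducing curve is active in no block.
\end{lemma}

\begin{proof}
Let $B = (i, fJ)$ and $B' = (j, f'J)$.
By \eqref{eq:lipschitz} and Lemma \ref{lem:zones} (1), every meridian disjoint from $x$ has height at least $5$ with respect to $f\beta$.
This proves the last assertion.
Similarly, every meridian disjoint from $x'$ has height at least $5$ with respect to $f'\beta$.
Both statements apply to $x$, so $f\beta = f'\beta$ by Lemma \ref{lem:two_heights}.

Put $h = f^{-1}f'$, so that $\bar h \in \Mod(W_\beta)$.
The sets $\pi(f^{-1}x)$ and $\pi(f^{-1}x')$ contain curves whose images in $S$ lie in $\U_i$ and $\bar h \U_j$, respectively.
By \eqref{eq:lipschitz} and Lemma \ref{lem:zones} (2), we have $i = j$ and $\bar h = 1$.
\end{proof}

If neither $x$ nor $x'$ is active in $B = (i, fJ)$, set
\[ \delta_B(x, x') = \sum_{hK \subset fJ} \big( \varepsilon_i(h^{-1}x') - \varepsilon_i(h^{-1}x) \big). \]
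Let $T_i = f_i T f_i^{-1} \in J^+$, and let $B_i$ be the block $(i, J)$.

\begin{lemma}\label{lem:block}
The sum $\delta_B(x,x')$ has only finitely many non-zero terms, and it vanishes if $x$ and $x'$ are disjoint.
For any reducing curve $x$, we have $\delta_{B_i}(x, T_i x) \neq 0$.
\end{lemma}

\begin{proof}
For the first two assertions, it suffices to treat the terms with $h$ in one coset of $J^+$.
After translating, we may take this coset to be $J^+$ itself.
Let $y \in f_i^{-1}\pi(x)$ and $y' \in f_i^{-1}\pi(x')$.
By Lemma \ref{lem:zones} (3), we have $\bar y, \bar y' \in \OO$ for all such choices.
The map $hK \mapsto e = \rho(f_i^{-1} h^{-1} f_i)$ is a bijection from $J^+/K$ onto the group
\[ E = \rho(f_i^{-1} J^+ f_i) < \pi_1(S,b), \]
and this group preserves $\D_b$.
Since $\pi(x)$ and $\pi(x')$ are connected, Lemma \ref{key_lemma} (1) gives
\[ \varepsilon_i(h^{-1}x) = \sigma(ey), \qquad \varepsilon_i(h^{-1}x') = \sigma(ey'). \]
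Finiteness now follows from Lemma \ref{key_lemma} (2).
If $x$ and $x'$ are disjoint, we can take $y = y'$ by Lemma \ref{lem:projection}.

Now let $x$ be a reducing curve, and let $x' = T_i x$.
Then $t \in E$, and we can take $y' = Ty$.
By Lemma \ref{key_lemma} (3), the terms with $h \in J^+$ have non-zero sum.
An element $h \in J - J^+$ exchanges the two caps, so $h^{-1} T_i h \in K$ and the corresponding term is zero.
\end{proof}

Let $\Z_i$ be the $\G$-invariant set of meridians that are active in some block of color $i$.
For $x, x' \notin \Z_i$, define
\[ \delta_i(x,x') = \sum_{B \text{ of color } i} \delta_B(x,x'). \]
This sum is finite.
Indeed, join $x$ to $x'$ by a path of successively disjoint meridians.
Only finitely many blocks have an active meridian on the path, by Lemma \ref{lem:active}, and every other block contributes zero, by Lemma \ref{lem:block}.
The function $\delta_i$ is $\G$-invariant, vanishes on disjoint pairs, and satisfies $\delta_i(x,x') + \delta_i(x',x'') = \delta_i(x,x'')$.

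\begin{lemma}\label{lem:independent}
For any reducing curve $x$, we have $\delta_i(x, T_j x) \neq 0$ if and only if $i = j$.
\end{lemma}

\begin{proof}
The meridian $d_j = f_j(d)$ is fixed by $T_j$.
It is active in $B_j$ since $\bar d \notin \OO$, and hence it is active in no other block.
For $B \neq B_j$, we may therefore write
\[ \delta_B(x, T_j x) = \delta_B(x, d_j) - \delta_B(T_j x, T_j d_j) = \delta_B(x, d_j) - \delta_{T_j^{-1}B}(x, d_j). \]
As above, $\delta_B(x,d_j)$ is non-zero for only finitely many $B \neq B_j$.
Since $T_j$ permutes the blocks of color $i$ other than $B_j$, their contributions to $\delta_i(x, T_j x)$ add up to zero.
The result follows from Lemma \ref{lem:block}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_theorem}]
We use the disk complex of $V$, whose simplices are the sets of pairwise disjoint meridians.
It is contractible \cite{McC91}.
By Lemma \ref{lem:active}, each simplex meets at most one of the sets $\Z_i$.
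Let $\Z$ be their union, and let $a_1, a_2, \ldots$ be a basis of $F_\infty$.

Fix a reducing curve $x_0$.
For each $i$, extend the function $\delta_i(x_0, \cdot)$ arbitrarily to an integer-valued function $n_i$ on all meridians.
Label an oriented edge from $x$ to $x'$ by
\[ \prod_i a_i^{\,n_i(x') - n_i(x)} \in F_\infty. \]
The $i$th factor is trivial unless the edge meets $\Z_i$.
So the labels on the edges of a triangle are powers of a single $a_i$, and their product around the triangle is trivial.
By simple connectivity, the product of the labels along a path from $x$ to $x'$ depends only on the endpoints.
Denote it by $\theta(x,x')$.

Suppose that $x, x' \notin \Z$, and cut a path between them at all of its vertices outside $\Z$.
A resulting subpath with no interior vertices contributes $1$.
Any other subpath has all its interior vertices in a single $\Z_i$, and contributes $a_i^{\delta_i(v,v')}$, where $v$ and $v'$ are its endpoints.
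This description is $\G$-invariant, so $\theta(fx, fx') = \theta(x,x')$ for all $f \in \G$.
It follows that
\[ \Theta : \G \to F_\infty, \qquad \Theta(f) = \theta(x_0, f x_0), \]
is a homomorphism.

The exponent sum of $a_i$ in $\Theta(f)$ is $\delta_i(x_0, fx_0)$.
By Lemma \ref{lem:independent}, the elements $\Theta(T_j)$ are linearly independent in the abelianization of $F_\infty$.
Hence the image of $\Theta$ is a free group of countably infinite rank.

Finally, no vertex $x$ of $\mathcal{R}(\Sigma)$ or $\mathcal{P}(V)$ lies in $\Z$.
Indeed, each such vertex is disjoint from a reducing curve: for a primitive disk, use the sphere bounding a neighborhood of its union with a dual disk.
If $f$ preserves the component containing $x$, then $\theta(x, fx) = 1$, and therefore
\[ \Theta(f) = \theta(x_0, x)\, \theta(x, fx)\, \theta(fx, fx_0) = \theta(x_0,x)\, \theta(x, x_0) = 1. \qedhere \]
\end{proof}

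\begin{proof}[Proof of Corollary \ref{cor:stabilized}]
Let $g$ be the genus.
The splitting is the connected sum of a splitting of genus $g - 2 \geq 2$ and the genus-$2$ splitting of $S^3$.
If the first summand is not a double, Theorem \ref{main_theorem} applies.
If it is a double, regroup the genus-$1$ summands into a genus-$2$ splitting of $S^1 \times S^2$ and a genus-$(g-2)$ splitting of $\#^{g-3}(S^1 \times S^2)$.
Neither of these is a double, so the theorem applies again.
Both complexes are non-empty, and the stabilizer of each of their components has infinite index in $\G(\Sigma)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sphere}]
The groups $\G_0$ and $\G_1$ are finite, and $\G_2$ and $\G_3$ are finitely generated \cite{Goe33, FS18, CKL24}.
Let $g \geq 4$.
The standard Heegaard surface carries $g$ disjoint reducing curves, each cutting off one handle.
Every Powell element sends one of these curves to one of these curves, and so it lies in the kernel of $\Theta$.

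By \cite[Lemmas 2.1--2.3]{CKL24}, if two primitive disks in $V$ are connected by a primitive weak reducing sequence, then the reducing spheres associated with them and any dual disks lie in one component of $\mathcal{R}(\Sigma)$.
Hence no such sequence connects a primitive disk to its image under an element outside the kernel of $\Theta$.
\end{proof}

Some authors reserve the name Goeritz group for the subgroup of $\G(\Sigma)$ whose elements are isotopic to the identity in $M$.
Eyeglass twists come from isotopies of $M$ \cite{FS18}, so this subgroup contains all the $T_j$, and it too maps onto $F_\infty$.

The two genus assumptions in Theorem \ref{main_theorem} play different roles.
The assumption on $\Sigma_0$ gives $C$ a second boundary component of positive genus, to which the arc $\alpha$ is anchored.
The assumption on $\Sigma_1$ gives $C$ enough meridians to carry a pseudo-Anosov map.
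A single stabilization need not provide both, which leaves the following case open.

\begin{question}
Which once-stabilized irreducible Heegaard splittings have finitely generated Goeritz groups?
\end{question}

\medskip

\appendix
\section{Pseudo-Anosov maps and limits of meridians}\label{sec:appendix}

In this appendix, $S$ is any closed orientable surface of genus at least $2$, and closures are taken in $\PML(S)$.
We use the following standard facts \cite{FLP, Iva92}.
Let $\lambda^\pm$ be the attracting and repelling laminations of a pseudo-Anosov map.
They are minimal, filling and uniquely ergodic, so $i(\lambda^+, \mu) = 0$ only if $\mu = \lambda^+$ projectively.
The positive powers of the map converge to $\lambda^+$ uniformly on compact subsets of $\PML(S) - \{\lambda^-\}$.
Finally, an infinite subgroup of $\Mod(S)$ that preserves no multicurve contains a pseudo-Anosov map.

The first lemma is an argument of Kobayashi \cite{Kob88}, also used by Hempel \cite{Hem01}.

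\begin{lemma}\label{lem:neighborhood}
If $\lambda^+$ is not in the closure of a set $\mathcal{A}$ of curves, then for every $n$ it is not in the closure of the set of curves within distance $n$ of $\mathcal{A}$.
\end{lemma}

\begin{proof}
If $c_k \to \lambda^+$ and $c_k'$ is disjoint from $c_k$, then every accumulation point $\mu$ of the $c_k'$ satisfies $i(\lambda^+, \mu) = 0$.
Thus $c_k' \to \lambda^+$.
The lemma follows by induction on $n$.
\end{proof}

\begin{lemma}\label{lem:twisting}
Suppose that a group $\Gamma < \Mod(S)$ contains the twists about disjoint curves $c_1, \ldots, c_n$.
Then every positive combination of these curves lies in the closure of $\Gamma\lambda^+$.
\end{lemma}

\begin{proof}
For positive integers $k_j$, the images of $\lambda^+$ under the powers of $\prod_j \tau_{c_j}^{k_j}$ converge to $\sum_j k_j \, i(\lambda^+, c_j) \, c_j$.
These points are projectively dense among the positive combinations.
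\end{proof}

The next lemma is a form of the classical wave argument; compare \cite{Mas86}.

\begin{lemma}\label{lem:busting}
Let $H$ be a handlebody with boundary $S$.
A weighted multicurve $\mu$ that crosses every meridian of $H$ is not in the closure of $\M(H)$.
\end{lemma}

\begin{proof}
Choose a cut system of $H$ meeting the support of $\mu$ in as few points as possible.
Let $\Pi$ be the planar surface obtained by cutting $S$ along it.
Suppose that a meridian $m$ is very close to $\mu$.
Then every arc of $\mu \cap \Pi$ is parallel to an arc of $m \cap \Pi$.
An outermost subdisk of a disk bounded by $m$ gives an essential arc of $m \cap \Pi$ with both ends on the same copy of a curve $c$ of the cut system.
This arc can be isotoped off $\mu$.
Surgery on $c$ along it gives two meridians, which together meet $\mu$ at most as often as $c$ does.
Both cross $\mu$, so each meets $\mu$ less often than $c$.
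One of them can replace $c$ in the cut system, contrary to minimality.
\end{proof}

\begin{theorem}\label{thm:pA}
Let $H$ be a handlebody with boundary $S$, and let $a$ and $a'$ be distinct non-separating curves with $a \notin \M(H)$.
Suppose that a group $\Gamma < \Mod(S)$ contains the twists about $a$, $a'$ and all their band sums.
Then $\Gamma$ contains a pseudo-Anosov map whose attracting lamination is not in the closure of $\M(H)$.
\end{theorem}

\begin{proof}
Apply a high power of a pseudo-Anosov map of $S - a$ to a band sum of $a$.
This gives a band sum crossing each of any finitely many given non-peripheral curves in $S - a$.
The same holds for $a'$.
Hence every curve crosses $a$, $a'$ or one of their band sums, and so has infinite $\Gamma$-orbit.
Therefore $\Gamma$ contains a pseudo-Anosov map.
Let $\lambda^+$ be its attracting lamination.

We next extend $a$ to a pants decomposition $a, c_1, \ldots, c_n$ containing no meridian, adding one curve at a time.
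Let $Z$ be a complementary component of the curves already chosen that is not a pair of pants.
Its boundary curves are not meridians, so $\pi_1(Z)$ has infinite image in the free group $\pi_1(H)$.
On the other hand, killing all non-peripheral simple loops in $\pi_1(Z)$ leaves a group of order at most $2$.
So some non-peripheral curve in $Z$ is not a meridian, and we add it.

Every meridian crosses this pants decomposition.
Let $m$ be a band sum of $a$ crossing all the $c_j$, and put $m_k = (\tau_{c_1} \cdots \tau_{c_n})^k (m)$.
Each $m_k$ is a band sum of $a$, and
\[ a + \tfrac{1}{k}\, m_k \longrightarrow a + \sum_j i(m, c_j)\, c_j . \]
By Lemma \ref{lem:busting}, the limit is outside the closure of $\M(H)$, and hence so is $a + \frac{1}{k} m_k$ for large $k$.
By Lemma \ref{lem:twisting}, the same is true of some point of $\Gamma\lambda^+$.
This point is the attracting lamination of a conjugate of our map in $\Gamma$.
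\end{proof}

\begin{thebibliography}{99}

\bibitem{Akb08} E. Akbas, \emph{A presentation for the automorphisms of the $3$-sphere that preserve a genus two Heegaard splitting}, Pacific J. Math. \textbf{236} (2008), 201--222.

\bibitem{Beh06} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. \textbf{10} (2006), 1523--1578.

\bibitem{Cho08} S. Cho, \emph{Homeomorphisms of the $3$-sphere that preserve a Heegaard splitting of genus two}, Proc. Amer. Math. Soc. \textbf{136} (2008), 1113--1123.

\bibitem{CKL24} S. Cho, Y. Koda and J. H. Lee, \emph{The Powell Conjecture for the genus-three Heegaard splitting of the $3$-sphere}, arXiv:2402.07438.

\bibitem{CKL26} S. Cho, Y. Koda and J. H. Lee, \emph{A note on reducing spheres for the genus-$4$ Heegaard surface in the $3$-sphere}, arXiv:2604.15722.

\bibitem{CL22} S. Cho and J. H. Lee, \emph{Note on primitive disk complexes}, arXiv:2208.01852.

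\bibitem{CGK} T. H. Colding, D. Gabai and D. Ketover, \emph{Geometric methods in Heegaard theory}, arXiv:2002.00445.

\bibitem{FM12} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque \textbf{66--67} (1979).

\bibitem{FS18} M. Freedman and M. Scharlemann, \emph{Powell moves and the Goeritz group}, arXiv:1804.05909.

\bibitem{Goe33} L. Goeritz, \emph{Die Abbildungen der Brezelfl\"ache und der Vollbrezel vom Geschlecht $2$}, Abh. Math. Sem. Univ. Hamburg \textbf{9} (1933), 244--259.

\bibitem{Gor07} C. McA. Gordon, \emph{Problems}, Workshop on Heegaard Splittings, Geom. Topol. Monogr. \textbf{12} (2007), 401--411.

\bibitem{Hem01} J. Hempel, \emph{$3$-manifolds as viewed from the curve complex}, Topology \textbf{40} (2001), 631--657.

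\bibitem{Igu26} D. Iguchi, \emph{A proof of Powell's conjecture on the Goeritz group of $S^3$}, arXiv:2605.21905.

\bibitem{Iva92} N. V. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. \textbf{115}, Amer. Math. Soc., 1992.

\bibitem{Joh11} J. Johnson, \emph{Mapping class groups of once-stabilized Heegaard splittings}, arXiv:1108.5302.

\bibitem{KLS09} R. P. Kent IV, C. J. Leininger and S. Schleimer, \emph{Trees and mapping class groups}, J. Reine Angew. Math. \textbf{637} (2009), 1--21.

\bibitem{Kob88} T. Kobayashi, \emph{Heights of simple loops and pseudo-Anosov homeomorphisms}, Contemp. Math. \textbf{78} (1988), 327--338.

\bibitem{Li12} T. Li, \emph{Images of the disk complex}, Geom. Dedicata \textbf{158} (2012), 121--136.

\bibitem{Mas86} H. Masur, \emph{Measured foliations and handlebodies}, Ergodic Theory Dynam. Systems \textbf{6} (1986), 99--116.

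\bibitem{MS13} H. Masur and S. Schleimer, \emph{The geometry of the disk complex}, J. Amer. Math. Soc. \textbf{26} (2013), 1--62.

\bibitem{McC91} D. McCullough, \emph{Virtually geometrically finite mapping class groups of $3$-manifolds}, J. Differential Geom. \textbf{33} (1991), 1--65.

\bibitem{Pow80} J. Powell, \emph{Homeomorphisms of $S^3$ leaving a Heegaard surface invariant}, Trans. Amer. Math. Soc. \textbf{257} (1980), 193--216.

\bibitem{Sch04} M. Scharlemann, \emph{Automorphisms of the $3$-sphere that preserve a genus two Heegaard splitting}, Bol. Soc. Mat. Mexicana (3) \textbf{10} (2004), 503--514.

\bibitem{Sch20} M. Scharlemann, \emph{Generating the Goeritz group of $S^3$}, arXiv:2011.10613.

\bibitem{Sch22} M. Scharlemann, \emph{Powell's Conjecture on the Goeritz group of $S^3$ is stably true}, arXiv:2210.13629.

\bibitem{Wal68} F. Waldhausen, \emph{Heegaard-Zerlegungen der $3$-Sph\"are}, Topology \textbf{7} (1968), 195--203.

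\bibitem{Zup20} A. Zupan, \emph{The Powell conjecture and reducing sphere complexes}, J. Lond. Math. Soc. (2) \textbf{101} (2020), 328--348.

\end{thebibliography}

\end{document}
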